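\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{conv}[thm]{Convention}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\lt}{t$^2$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Lo}{\mathcal{L}_{\mathrm{orig}}}
\DeclareMathOperator{\rv}{rv}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dir}{dir}
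\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Lipschitz stratifications and t-stratifications]{Lipschitz stratifications and t-stratifications:\\ definable isotopies and complex rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Lipschitz stratification in a power-bounded o-minimal field is definably bi-Lipschitz trivial along its strata. This solves a problem of Halupczok and Yin. Over $\C$ we prove a converse to Mostowski's isotopy theorem: an analytic stratification is Lipschitz as soon as it can be trivialized, at all small scales, by maps which are Lipschitz-close to the identity. In particular, Mostowski's condition is a $C^1$-invariant of complex stratifications. Both results come from valued fields, where we answer two questions of Cubides Kovacsics and Halupczok: valuative Lipschitz stratifications are \lt-stratifications, and in an algebraically closed valued field every ring-definable t-stratification is arc-wise analytic.
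\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Mostowski \cite{Mos} introduced Lipschitz stratifications in order to obtain bi-Lipschitz triviality along strata. They exist for complex analytic sets, for subanalytic sets \cite{Par88,Par94} and in power-bounded o-minimal fields \cite{NV,HY}. They have two well-known drawbacks. They are defined by inequalities along chains of points whose geometric meaning is hard to see. Moreover, the trivializations are obtained by integrating vector fields, a procedure which leaves the semialgebraic category and is unavailable over real closed fields other than $\R$.

Valued fields offer another approach. Halupczok's \emph{t-stratifications} \cite{Hal} are defined directly by a triviality condition on valuative balls. Cubides Kovacsics and Halupczok \cite{CH} strengthened this condition twice, obtaining \emph{\lt-stratifications} and \emph{arc-wise analytic t-stratifications}, and they proved that \lt-stratifications are \emph{valuative Lipschitz stratifications}, the non-archimedean form of Mostowski's notion found in \cite{HY}. They asked whether the converse holds, and whether their hierarchy collapses for ring-definable stratifications of algebraically closed valued fields \cite[Questions~7.3.2 and 7.3.4]{CH}. We show that both answers are positive (Figure~\ref{fig}), and we use this to address the two drawbacks above.

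\begin{figure}[h]
\[
\begin{array}{lccccccc}
\text{o-minimal:} & & & \text{valuative Lipschitz} & \Longleftrightarrow & \text{\lt} & \Longrightarrow & \text{t}\\[4pt]
\text{algebraically closed:} & \text{arc-wise analytic} & \Longleftrightarrow & \text{valuative Lipschitz} & \Longleftrightarrow & \text{\lt} & \Longleftrightarrow & \text{t}
\end{array}
\]
\caption{Relations between the conditions, for stratifications whose strata are definable without the valuation.}\label{fig}
\end{figure}

For Whitney stratifications, a semialgebraic version of Thom's isotopy lemma is due to Coste and Shiota \cite{CS}. In the Lipschitz category, Valette \cite{Val05,Val21} showed that every set definable in a polynomially bounded structure has \emph{some} stratification which is definably bi-Lipschitz trivial. Whether a \emph{given} Lipschitz stratification has this property, or is bi-Lipschitz trivial at all when the field is not $\R$, is a problem raised in the introduction of \cite{HY}; we solve it. Our result over $\C$ is a Lipschitz counterpart of Teissier's theorem \cite{Tei} that Whitney's conditions imply Verdier's: a qualitative condition forces a linear estimate.

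\subsection{Summary of the main new concepts and results}
The proofs rest on two notions.
\begin{enumerate}
\item \emph{Finite triviality} (Definition~\ref{def:fin}) only asks that finite sets of points can be moved along the strata with small distortion. No definability or coherence is required.
\item From these moves we build a \emph{canonical translater} on each ball (Theorem~\ref{thm:alpha}). It is definable, and it inherits every bound on the distortion which holds for finite sets.
\end{enumerate}
The results are the following.
\begin{enumerate}\setcounter{enumi}{2}
\item \emph{Lipschitz stratifications are definably bi-Lipschitz trivial} (Theorem~\ref{thm:isotopy}). On a ball of radius $\rho$ around a point $x$ of the $d$-dimensional stratum, the trivialization differs from the identity by a map with Lipschitz constant $C\rho/\dist(x,X_{d-1})$, where $X_{d-1}$ is the union of the lower strata.
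\item \emph{Over $\C$, trivializations close to the identity characterize Lipschitz stratifications} (Theorem~\ref{thm:converse}), even if no rate is prescribed. Hence Mostowski's condition is preserved by real $C^1$-diffeomorphisms (Corollary~\ref{cor:C1}).
\item \emph{Valuative Lipschitz stratifications and \lt-stratifications are the same} (Theorems~\ref{thm:real} and \ref{thm:acf}).
\item \emph{In algebraically closed valued fields, ring-definable t-stratifications are arc-wise analytic} (Theorem~\ref{thm:acf}).
\end{enumerate}
Some ingredients are adapted from earlier work. Building translaters recursively by averaging over finite sets goes back to \cite[Proposition~3.19]{Hal} and \cite[Lemma~5.2.6]{CH}. Non-definable risometries are studied in \cite{BH}. The passage between chain conditions and Lipschitz vector fields (Lemma~\ref{lem:ext} and the last step in the proof of Theorem~\ref{thm:converse}) follows Mostowski and Parusi\'nski \cite{Mos,Par88}.

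\subsection{Structure of the paper}
Section~\ref{sec:setting} fixes the setting and recalls the definitions. Section~\ref{sec:t} constructs the canonical translater. Section~\ref{sec:t2} shows that Lipschitz stratifications are finitely trivial with linear distortion, and Section~\ref{sec:iso} deduces the definable isotopy theorem. Section~\ref{sec:complex} treats the complex case, and Section~\ref{sec:future} contains two questions.

\subsection{Advice for the impatient reader}
Take for $K$ a field of real or complex Puiseux series, and read Definition~\ref{def:fin} and the statement of Theorem~\ref{thm:alpha}. Sections~\ref{sec:iso} and \ref{sec:complex} are independent of each other.

\section{Setting}\label{sec:setting}

\subsection{Notation for valued fields}
As in \cite{CH}, $K$ is a non-trivially valued field of equi-characteristic $0$ and the valuation $v\colon K\to\Gamma$ is written multiplicatively. The value group will always be divisible. We write $\cO$, $\cM$, $\bar K$ for the valuation ring, its maximal ideal and the residue field. For a vector or a matrix, $v$ is the maximum over the entries. The open ball of radius $r$ around $x$ is $B(x,{<}r)$. We count $K^n$ as an open ball of radius $\infty$ and put $\gamma/\infty=0$. The equation $\rv(x)=\rv(y)$ means that $x=y$ or $v(x-y)<v(x)$, and $\dir(x)=\res(Kx)\subseteq\bar K^n$ is the direction of $x$.

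\begin{defn}
A \emph{tolerance} is a set $\fd\subseteq\Gamma$ which is either $\{\gamma:\gamma<1\}$ or $\{\gamma:\gamma\le\delta\}$ for some $0<\delta<1$. A map $\varphi\colon A\to K^n$, where $A\subseteq K^n$, is a \emph{$\fd$-risometry} if
\[
v\big((\varphi(x)-x)-(\varphi(y)-y)\big)\in\fd\cdot v(x-y)\qquad\text{for all }x,y\in A.
\]
For the two kinds of tolerances, we speak of \emph{risometries} and \emph{$\delta$-risometries}, respectively.
\end{defn}

These maps are isometric embeddings, and compositions and inverses of $\fd$-risometries are $\fd$-risometries.

\begin{fact}[{\cite[Lemma~2.15]{Hal}}]\label{fact:unique}
There is at most one risometry between two finite sets of the same cardinality.
\end{fact}

Let $\bar V\subseteq\bar K^n$ be a subspace of dimension $d$. Its \emph{pivots} are the $d$ indices which occur as the position of the first non-zero coordinate of a vector in $\bar V$. The \emph{pivot projection} $\pi\colon K^n\to K^d$ keeps these coordinates. It is bijective on $\bar V$. So if $\dir(x)\subseteq\bar V$, then $v(x)=v(\pi x)$, and $\rv(x)$ is determined by $\rv(\pi x)$. If $\bar V\subseteq\bar V'$, then every pivot of $\bar V$ is a pivot of $\bar V'$.

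\subsection{Model-theoretic setting}

\begin{conv}
We fix closed sets $\emptyset=X_{-1}\subseteq X_0\subseteq\dots\subseteq X_n=\bB$ with $\dim X_j\le j$, and we put $S_j=X_j\setminus X_{j-1}$ and $\cS=(S_j)_j$. There are three settings.
\begin{itemize}
\item[(OMIN)] $K$ is a power-bounded o-minimal field in a language $\Lo$, $\cO$ is the convex hull of an elementary substructure, $\bB=K^n$, and the $X_j$ are $\Lo(K)$-definable.
\item[(ACF)] $K$ is algebraically closed, $\bB=K^n$, and the $X_j$ are Zariski closed. We allow $K$ to carry an analytic structure in the sense of \cite{CL}.
\item[(AN)] $K$ is a non-principal ultrapower of $\C$ over $\mathbb N$, $\cO$ is the ring of finite elements, $\bB=\cM^n$, and the $X_j$ come from germs of complex analytic sets at $0$.
\end{itemize}
In (OMIN) and (ACF), ``definable'' allows parameters and the valuation.
\end{conv}

Closedness is not a restriction for the questions of \cite{CH}: it is automatic for t-stratifications \cite[Fact~3.1.14]{CH} and it is part of the definition of a stratification in \cite{HY}.

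Since the theory of algebraically closed non-trivially valued fields of equi-characteristic $0$ is complete, in (ACF) the pure valued field $K$ has an elementary extension of the form $R[i]$, where $R$ is real closed with a convex valuation. There, and in the other two settings, we have a Euclidean norm with $v(\|x\|)=v(x)$. Consequently, in (OMIN) and (ACF) the distance $v(x-X_j)$ to a non-empty $X_j$ is attained. In all settings, a projection $X_j\to K^j$ has finite fibers over a dense set, and the number of isolated points in the fibers of a linear projection is bounded. We will also use the following remark.

\begin{fact}\label{fact:sup}
If all elements of a non-empty set which is definable in an o-minimal field with a convex valuation, without using the valuation, have valuation $\le\gamma$ (resp.\ $<\gamma$), then so does its supremum.
\end{fact}
Indeed, the set is bounded and contains an element with the same valuation as the supremum.

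\begin{fact}\label{fact:omin}
Assume \textup{(OMIN)}.
\begin{enumerate}
\item The domain of a definable map $[0,1]\to K^n$ is a finite union of convex sets, on each of which it agrees with an $\Lo(K)$-definable map \textup{(\cite[\S3]{DL}, \cite[\S2]{vdD})}.
\item A definable risometry from a ball to itself is surjective \textup{(\cite[Lemma~2.33]{Hal}, which applies by \cite{CHR})}.
\end{enumerate}
\end{fact}

\subsection{Stratifications}
The next two definitions concern (OMIN) and (ACF).

\begin{defn}[\cite{Hal,CH}]
$\cS$ is a \emph{t-stratification} if for every $d$ and every open or closed ball $B'$ disjoint from $X_{d-1}$, there are a definable bijective risometry $\varphi\colon B'\to B'$ and a subspace $U\subseteq K^n$ of dimension $d$ such that each \emph{arc} $\varphi((x+U)\cap B')$ lies in a single $S_j$.

It is a \emph{\lt-stratification} if $\varphi$ and $U$ can be chosen such that the arcs are definable strictly $C^1$ manifolds and the following holds. For $x_0\in B'$ and distinct points $x_1,x_2$ of one arc, there is a vector $w$ tangent at $x_0$ to the arc through $x_0$ with
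\begin{equation}\label{eq:t2}
v(x_1-x_2-w)\le v(x_1-x_2)\cdot\max\{v(x_0-x_1),v(x_0-x_2)\}/\operatorname{rad}(B'),
\end{equation}
where the inequality is required to be strict if $B'$ is closed.

In (ACF), $\cS$ is an \emph{arc-wise analytic t-stratification} if the arcs can be chosen to be graphs of analytic maps over a coordinate projection which is bijective on $\res(U)$; see \cite[Lemma~5.2.2]{CH}.
\end{defn}

When the $S_j$ are $C^1$ manifolds of dimension $j$, we write $T_x$ for the tangent space at $x$ of the one containing $x$. For subspaces of equal dimension, $\Delta(V,V')\le\gamma$ means that each vector $w$ of either space is within $\gamma\,v(w)$ of the other space.

\begin{defn}[\cite{HY}, {\cite[Definition~4.2.5]{CH}}]
A \emph{val-chain} is a sequence of points $a_i\in S_{d_i}$, $0\le i\le m$, with $d_0\ge d_1>\dots>d_m$, such that for $i\ge1$ the distance $\lambda_i=v(a_0-a_i)$ is less than $v(a_0-X_{d_i-1})$, and equal to $v(a_0-X_{d_{i-1}-1})$ if $d_{i-1}>d_i$. Put $\lambda_{m+1}=v(a_0-X_{d_m-1})$; the distance to $\emptyset$ is $\infty$.

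$\cS$ is a \emph{valuative Lipschitz stratification} if each $S_j$ is a $C^1$ manifold of dimension $j$ and for each val-chain there are subspaces $V_{i,j}$ of dimension $d_j$, for $0\le i\le j\le m$, with
\[
T_{a_i}=V_{i,i}\supseteq V_{i,i+1}\supseteq\dots\supseteq V_{i,m},\qquad \Delta(V_{i,j},V_{i+1,j})\le\lambda_{i+1}/\lambda_{j+1}\quad(i<j).
\]
\end{defn}

We also need the archimedean notion, for a stratification with closed skeleta $X_j$ and $C^1$ strata $S_j$ of dimension $j$. Let $P_a$ be the orthogonal projection onto $T_a$.

\begin{defn}[\cite{Mos,Par88}, {\cite[Definition~1.2.4]{HY}}]
Fix $c>1$. A \emph{plain chain} is a sequence $a_i\in S_{d_i}$ with $d_0>\dots>d_m$ and $\|a_0-a_i\|<c\dist(a_0,X_{d_i})$ for $i\ge1$, such that an index $k\in[d_m,d_0)$ occurs among the $d_i$ if and only if $\dist(a_0,X_{k-1})\ge2c^2\dist(a_0,X_k)$. An \emph{augmented chain} is a plain chain $a_0,a_2,\dots,a_m$ together with $a_1\in S_{d_1}$, where $d_1=d_0$ and $\|a_0-a_1\|\le\dist(a_0,X_{d_0-1})/2c$. The stratification is \emph{Lipschitz} if for some constant $C$, the norms
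\[
\|(1-P_{a_0})P_{a_1}\cdots P_{a_m}\|\quad\text{and}\quad\|(P_{a_0}-P_{a_1})P_{a_2}\cdots P_{a_m}\|
\]
are at most $C\|a_0-a_1\|/\dist(a_0,X_{d_m-1})$, for plain and for augmented chains respectively.
\end{defn}

For stratifications of $R^n$, with $R$ o-minimal, we follow \cite{HY} and put $\dist(x,\emptyset)=\infty$. Nothing is lost by stratifying the whole space, since the complement of a closed set can be added to $S_n$. For analytic germs we put $\dist(x,\emptyset)=1$, as is customary, and only consider chains in a neighbourhood of $0$.

\begin{fact}\label{fact:known}
\begin{enumerate}
\item In \textup{(OMIN)} and \textup{(ACF)}, a \lt-stratification is a valuative Lipschitz stratification \textup{\cite[Theorem~4.2.6]{CH}}.
\item In \textup{(OMIN)}, if $\cS$ is $\Lo$-definable without parameters, then it is Lipschitz if and only if it is valuative Lipschitz \textup{\cite[Propositions~1.6.11 and 1.8.3]{HY}}.
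\end{enumerate}
\end{fact}

\section{t-Stratifications from finite configurations}\label{sec:t}

This section applies to all three settings. From now on, $B\subseteq\bB$ denotes an open ball of finite radius $r$, and $d=d(B)$ is the least index such that $X_d$ meets $B$.

\subsection{Finite triviality}
A map $\varphi\colon A\to\bB$ is \emph{compatible} if $\varphi(A\cap X_j)\subseteq X_j$ for all $j$.

\begin{defn}\label{def:fin}
$\cS$ is \emph{finitely $\fd$-trivial} if for every $B$ there is a $d$-dimensional subspace $\bar V_B\subseteq\bar K^n$, with pivot projection $\pi=\pi_B$, which has the following property. For every finite $A\subseteq B$ and every $e\in K^d$ with $v(e)\in\fd r$, there is a compatible $\fd$-risometry $\varphi\colon A\to B$ such that
\[
\pi(\varphi(x)-x)=e\quad\text{and}\quad\dir(\varphi(x)-x)\subseteq\bar V_B\qquad(x\in A).
\]
We call $\varphi$ a \emph{move by $e$}. For $\fd=\{\gamma<1\}$ we say that $\cS$ is \emph{finitely trivial}.
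\end{defn}

Every t-stratification is finitely trivial. Indeed, by \cite[Lemma~3.1.5]{CH} a trivializing risometry $\varphi$ of $B$ can be chosen with $\pi\circ\varphi=\pi$, and conjugating a translation along $U$ by $\varphi$ gives a move.

For the rest of Section~\ref{sec:t} we assume that $\cS$ is finitely trivial. Put $\Sigma_B(u)=X_d\cap B\cap\pi^{-1}(u)$ for $u\in\pi(B)$.

\begin{lem}\label{lem:sheets}
\begin{enumerate}
\item $X_d\cap B$ is the disjoint union of the images of finitely many sections $a_1,\dots,a_N\colon\pi(B)\to B$ of $\pi$, called the \emph{sheets}. The terms $\rv(a_i(u)-a_k(u))$ do not depend on $u$, and $\dir(a_i(u)-a_i(u'))\subseteq\bar V_B$.
\item All sufficiently short secants of $X_d\cap B$ have their direction in $\bar V_B$, and each line of $\bar V_B$ is the direction of arbitrarily short secants at each point. In particular, $\bar V_B$ is unique.
\item If $B'\subseteq B$ is an open ball, then $\bar V_B\subseteq\bar V_{B'}$.
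\end{enumerate}
\end{lem}

\begin{proof}
Moves inject the finite subsets of any $\Sigma_B(u)$ into any other $\Sigma_B(u')$. One of these sets is finite and one is non-empty, so all have the same finite cardinality $N\ge1$. By Fact~\ref{fact:unique}, the moves induce a unique risometry between any two of them. This gives (1). Since $v(a_i(u)-a_i(u'))=v(u-u')$, two points which are closer than all $v(a_i(u)-a_k(u))$, $i\ne k$, lie on the same sheet. This gives (2). For (3), apply small moves in $B$ to a point of $X_{d(B')}\cap B'$ and use (2) for $B'$.
\end{proof}

Now fix a tolerance $\fd$ such that $\cS$ is also finitely $\fd$-trivial. By (2), the spaces $\bar V_B$ are the same for both tolerances.

\begin{lem}\label{lem:variable}
Let $A\subseteq B$ be finite, and let $e_x\in K^d$, for $x\in A$, satisfy $v(e_x)\in\fd r$ and $v(e_x-e_y)\in\fd\,v(x-y)$. Then there is a compatible $\fd$-risometry $\psi\colon A\to B$ with $\pi(\psi(x)-x)=e_x$ and $v(\psi(x)-x)\le\max_yv(e_y)$.
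\end{lem}

\begin{proof}
We use induction on $|A|$. After a move by $e_{x_0}$, for some $x_0\in A$, we may assume that $e_{x_0}=0$ and $|A|>1$. Then $v(e_x)\in\fd\lambda$ for all $x$, where $\lambda$ is the diameter of $A$. Apply the induction hypothesis to the intersection of $A$ with each open ball of radius $\lambda$. Points in different balls have distance $\lambda$ and are displaced by amounts in $\fd\lambda$, so the union of the resulting maps is a $\fd$-risometry.
\end{proof}

\subsection{The canonical translater}

\begin{defn}
Let $t\in K^n$ with $B+t\subseteq\bB$. The pair $(B,t)$ is \emph{$\fd$-admissible} if every finite $A\subseteq B$ has a compatible $\fd$-risometry $\varphi\colon A\to B+t$ with $v(\varphi(x)-x-t)\in\fd r$ for all $x\in A$, and if the same holds for $(B+t,-t)$. For $\fd=\{\gamma<1\}$ we just say \emph{admissible}.
\end{defn}

For example, $(B,t)$ is $\fd$-admissible if $v(t)\in\fd r$. If $(B,t)$ and $(B+t,t')$ are $\fd$-admissible, then so is $(B,t+t')$.

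Let $(B,t)$ be $\fd$-admissible. Then $d(B+t)=d$, and $\bar V_{B+t}=\bar V_B$ by Lemma~\ref{lem:sheets}(2). Composing $\varphi$ with a map given by Lemma~\ref{lem:variable} in $B+t$, we can arrange that $\pi(\varphi(x)-x)=\pi t$ for all $x\in A$. We then call $\varphi$ \emph{exact}.

We define a map $\Phi^B_t\colon B\to B+t$ by descending induction on $d$, writing $\theta_t(x)=\Phi^B_t(x)-x$. Exact maps in both directions show that there is a bijective risometry $\Sigma_B(u)\to\Sigma_{B+t}(u+\pi t)$. On $\Sigma_B(u)$, let $\Phi^B_t$ be this risometry. By Fact~\ref{fact:unique}, every exact map whose domain contains $\Sigma_B(u)$ agrees with it there. Hence $\Phi^B_t$ is a $\fd$-risometry on $X_d\cap B$, and $v(\theta_t(a)-t)\in\fd r$ for $a\in X_d\cap B$.

For $x\in B$, let $r_x$ be the distance from $x$ to $\Sigma_B(\pi x)$, and let $N(x)\subseteq\Sigma_B(\pi x)$ be the set of points at which it is attained. By Lemma~\ref{lem:sheets}, $r_x=v(x-X_d)$. If $x\notin X_d$, put
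\[
B_x=B(x,{<}r_x),\qquad t_x=\frac1{|N(x)|}\sum_{a\in N(x)}\theta_t(a),\qquad\Phi^B_t(x)=\Phi^{B_x}_{t_x}(x).
\]
This makes sense because $d(B_x)>d$ and $(B_x,t_x)$ is $\fd$-admissible. To see the latter, let $a\in N(x)$ and note that $v(t_x-\theta_t(a))\in\fd r_x$. Given a finite $A\subseteq B_x$, take an exact map $\varphi$ on $A\cup\Sigma_B(\pi x)$. Each $y\in A$ has distance $r_x$ from $a$, so $v(\varphi(y)-y-t_x)\in\fd r_x$. The points of $B_x+t_x$ have distance $r_x$ from $\Phi^B_t(a)$, so the same argument works in the other direction.

The map $\Phi^B_t$ depends only on $B$, $B+t$ and $\pi t$. In particular it does not depend on $\fd$.

\begin{prop}\label{prop:Phi}
Let $(B,t)$ be $\fd$-admissible and $x,x'\in B$.
\begin{enumerate}
\item $\Phi^B_t$ is compatible, $\pi\theta_t(x)=\pi t$ and $v(\theta_t(x)-t)\in\fd r$.
\item If $v(t-t')\in\fd r$, then $v(\theta_t(x)-\theta_{t'}(x'))$ is at most $v(t-t')$ or lies in $\fd\,v(x-x')$.
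\item $\Phi^B_0=\id$, and $\Phi^{B+t}_{t'}\circ\Phi^B_t=\Phi^B_{t+t'}$ if $(B+t,t')$ is $\fd$-admissible.
\end{enumerate}
Hence $\Phi^B_t$ is a bijective $\fd$-risometry which preserves each $S_j$.
\end{prop}

\begin{proof}
We use descending induction on $d$. Applying (1) to $(B_x,t_x)$, we get
\begin{equation}\label{eq:star}
v(\theta_t(x)-\theta_t(a))\in\fd r_x\qquad\text{for }a\in N(x),
\end{equation}
which also holds trivially if $x\in X_d$. Since the pivots of $\bar V_B$ are among those of $\bar V_{B_x}$, statement (1) follows.

(2) First let $x,x'\in X_d$. Then $v(\theta_t(x)-\theta_t(x'))\in\fd\,v(x-x')$. By Fact~\ref{fact:unique}, the points $\Phi^B_t(x')$ and $\Phi^B_{t'}(x')$ lie on the same sheet, so their distance is $v(\pi t-\pi t')$. This settles that case.

If $v(x-x')\ge r_x$, then $r_{x'}\le v(x-x')$. Any $a\in N(x)$ and $a'\in N(x')$ satisfy $v(a-a')\le v(x-x')$, and we conclude by \eqref{eq:star} and the first case.

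If $v(x-x')<r_x$, then $B_x=B_{x'}$, and $N(x)$ and $N(x')$ lie on the same sheets. By the first case, $\gamma=v(t_x-t'_{x'})$ is at most $v(t-t')$ or lies in $\fd\,v(x-x')$. If $\gamma\in\fd r_x$, we apply (2) in $B_x$. Otherwise, (1) in $B_x$ gives $v(\theta_t(x)-\theta_{t'}(x'))=\gamma$.

(3) On $X_d$ this follows from Fact~\ref{fact:unique}. Let $x\notin X_d$ and $y=\Phi^B_t(x)$. By (2), $\Phi^B_t$ is a risometry, so it maps $N(x)$ onto $N(y)$. Thus $B_y=B_x+t_x$ and $t_x+t'_y=(t+t')_x$, and the induction hypothesis applies.
\end{proof}

For $e\in K^d$ with $v(e)<r$, put $\alpha_e=\alpha^B_e=\Phi^B_t$, where $t$ has the entries of $e$ at the pivots and zeros elsewhere. We call $(\alpha_e)_e$ the \emph{canonical translater} of $B$.

\begin{thm}\label{thm:alpha}
Let $\cS$ be finitely trivial.
\begin{enumerate}
\item Each $\alpha_e$ is a bijective risometry of $B$ which preserves each $S_j$. We have $\alpha_e\alpha_{e'}=\alpha_{e+e'}$, $\pi(\alpha_ex-x)=e$ and $\dir(\alpha_ex-x)\subseteq\bar V_B$.
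\item If $\cS$ is finitely $\fd$-trivial for all tolerances $\fd$, then
\begin{equation}\label{E1}\tag{E1}
v\big((\alpha_ex-x)-(\alpha_ex'-x')\big)\le v(e)\,v(x-x')/r\qquad(x,x'\in B).
\end{equation}
\item In \textup{(OMIN)} and \textup{(ACF)}, $\alpha^B_e(x)$ is definable uniformly in $B$, $e$ and $x$, and $\cS$ is a t-stratification.
\end{enumerate}
\end{thm}

\begin{proof}
In (1), only the direction remains to be checked. For $x\in X_d$ this is Lemma~\ref{lem:sheets}, and for $v(e)\ge r_x$ it follows from \eqref{eq:star}. Let $v(e)<r_x$. Then $t_x$ is an average of vectors with the same $\rv$, so $\dir(t_x)\subseteq\bar V_B$ and $v(t_x)=v(e)$. Thus $\Phi^{B_x}_{t_x}$ belongs to the canonical translater of $B_x$, and by induction $\dir(\alpha_ex-x)\subseteq\bar V_{B_x}$. As $\alpha_ex-x$ and $t_x$ have the same image under $\pi_{B_x}$, they have the same $\rv$.

For (2), apply Proposition~\ref{prop:Phi} with $\fd=\{\gamma\le v(e)/r\}$.

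(3) The recursion has depth at most $n$, the space $\bar V_B$ is definable by Lemma~\ref{lem:sheets}(2), and the sets $\Sigma_B(u)$ have bounded cardinality. This gives definability.

Let $B'$ be a ball of finite radius disjoint from $X_{d'-1}$. It lies in an open ball $B$ with $d=d(B)\ge d'$, since the distance to $X_{d'-1}$ is attained. Choose $d'$ of the pivots of $\bar V_B$. Let $\pi'$ be the corresponding projection, and identify its target with a coordinate subspace $E\subseteq K^d$. Let $\ell\colon K^d\to K^n$ be a linear section of $\pi$ with entries in $\cO$ whose image has residue $\bar V_B$. Fix $x_0\in B'$ and put
\[
\varphi(y+\ell e)=\alpha_e(y)\qquad(y\in B',\ \pi'y=\pi'x_0,\ e\in E,\ y+\ell e\in B').
\]
By (1), $\varphi$ is a bijection of $B'$. It is a risometry, because $v(y-y'+\ell(e-e'))=\max\{v(y-y'),v(e-e')\}$, while $\alpha_ey-\alpha_ey'$ and $\alpha_ey'-\alpha_{e'}y'$ have the same $\rv$ as $y-y'$ and $\ell(e-e')$. For $U=\ell(E)$, its arcs are the sets
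\begin{equation}\label{eq:arcs}
\{\alpha_e(x):e\in E,\ v(e)<r\}\cap B'.
\end{equation}
Finally, the construction shows that $\alpha^B$ restricts to the canonical translater of each open sub-ball which meets $X_d$. So the translaters of large balls glue, and the same formula works for $B'=K^n$.
\end{proof}

\subsection{Second order estimates}

\begin{prop}\label{prop:t2}
Assume \textup{(OMIN)} or \textup{(ACF)}. Suppose that for every $B$, \eqref{E1} holds and there are linear maps $D_x=D^B_x\colon K^d\to K^n$ with
\begin{equation}\label{E2}\tag{E2}
v(\alpha_ex-x-D_xe)\le v(e)^2/r\qquad(x\in B,\ v(e)<r).
\end{equation}
Then $v(D_x-D_{x'})\le v(x-x')/r$, and $\cS$ is a \lt-stratification. If $X_{d-1}=\emptyset\ne X_d$, then $\cS$ is invariant under translation by $T_x$ for $x\in S_d$.
\end{prop}

\begin{proof}
The estimate follows by applying \eqref{E1} and \eqref{E2} to $\lambda e$ and letting $\lambda\to0$. For $x_1=\alpha_e(x_2)$ and $x_0\in B$ we then have
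\[
v(x_1-x_2-D_{x_0}e)\le v(e)\max\{v(e),v(x_0-x_2)\}/r,\qquad v(e)=v(x_1-x_2).
\]
Thus the arcs \eqref{eq:arcs} are graphs of strictly $C^1$ maps, with tangent spaces $D_x(E)$. They satisfy \eqref{eq:t2}, strictly if $B'$ is closed, because then $\operatorname{rad}(B')<r$. For $B'=K^n$ we may let $r\to\infty$ and obtain $\alpha_ex=x+De$ with a constant linear map $D$. This also gives the last assertion.
\end{proof}

\section{Lipschitz stratifications are \lt-stratifications}\label{sec:t2}

In this section we assume (OMIN) or (ACF), and $\cS$ is a valuative Lipschitz stratification. Given $B$, we fix $x_*\in S_d\cap B$ and let $\pi$ be the pivot projection of $\res(T_{x_*})$.

\subsection{Lipschitz vector fields on finite sets}

\begin{lem}\label{lem:ext}
Let $A\subseteq B$ be finite with $x_*\in A$. There are linear maps $\Xi_x\colon K^d\to T_x$, for $x\in A$, with $\pi\Xi_x=\id$ and $v(\Xi_x-\Xi_y)\le v(x-y)/r$.
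\end{lem}

\begin{proof}
It suffices to extend a given $\xi(x_*)\in T_{x_*}\cap\cO^n$ to vectors $\xi(x)\in T_x$ with $v(\xi(x)-\xi(y))\le v(x-y)/r$. Indeed, doing this for a basis gives maps $\Xi_x$ with $\pi\Xi_x\equiv\id$ modulo $\cM$, and we may then replace $\Xi_x$ by $\Xi_x(\pi\Xi_x)^{-1}$.

Adding points for $j=n-1,\dots,d$ in turn, we may assume that for all $x\in A$ and $j\ge d$ the distance $v(x-X_j)$ is attained in $A$. Order $A$ by increasing dimension of the strata, starting with $x_*$, and define $\xi$ in this order. Let $a_0\in S_{d_0}$ be the next point and let $a_1\in S_{d_1}$ be a nearest earlier point, with $d_1$ minimal. By the ultrametric inequality, we only need a vector of $T_{a_0}$ within $v(a_0-a_1)/r$ of $\xi(a_1)$. This is trivial if $d_0=n$.

Otherwise, as long as $d_i>d$, let $a_{i+1}\in S_{d_{i+1}}$ be a point of $A\cap X_{d_i-1}$ nearest to $a_0$, with $d_{i+1}$ minimal. This produces a val-chain with $d_m=d$ and $\lambda_{m+1}\ge r$. We show by descending induction on $i\ge1$ that
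\[
\xi(a_i)=\sum_{j=i}^mw_{i,j},\qquad w_{i,j}\in V_{i,j},\quad v(w_{i,m})\le1,\quad v(w_{i,j})\le\lambda_{j+1}/r\ \text{ for }j<m.
\]
This is clear for $i=m$. Suppose it holds for $i+1$, where $i\ge0$. For $j>i$, the bound on $\Delta(V_{i,j},V_{i+1,j})$ gives $w_{i,j}\in V_{i,j}$ with $v(w_{i,j})=v(w_{i+1,j})$ and $v(w_{i,j}-w_{i+1,j})\le\lambda_{i+1}/r$. Their sum $w$ lies in $T_{a_i}$ and is within $\lambda_{i+1}/r$ of $\xi(a_{i+1})$. If $i\ge1$, then $\xi(a_i)$ is also within $\lambda_{i+1}/r$ of $\xi(a_{i+1})$, and we put $w_{i,i}=\xi(a_i)-w$. If $i=0$, then $w$ is the vector we were looking for.
\end{proof}

\subsection{Moving finite sets}
We cannot integrate these vector fields. Instead, we follow the minimal distortion of a moving configuration, which is a definable function of time.

\begin{prop}\label{prop:move}
$\cS$ is finitely $\fd$-trivial for every tolerance $\fd$, with $\bar V_B=\res(T_{x_*})$.
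\end{prop}

\begin{proof}
Let $x_1,\dots,x_N\in B$ be distinct, with $x_i\in S_{j_i}$, and let $0<v(e)<r$. We must find a move by $e$ which is a $\delta$-risometry, where $\delta=v(e)/r$. The hypothesis and the conclusion are first order, so in (ACF) we may assume that $K=R[i]$ with $R$ real closed. In (OMIN) put $R=K$.

Let $\ell=\Xi_{x_*}$ be the inverse of $\pi|_{T_{x_*}}$ and put $\delta'=\max\{\delta,\max_iv(x_i-x_*)/r\}<1$. Choose $\eta,\eta'\in R_{>0}$ of valuations $\delta,\delta'$. For $\tau\in[0,1]$, let $Z_\tau$ be the set of $y\in\prod_iX_{j_i}$ with $\pi y_i=\pi x_i+\tau e$, and put
\[
f(\tau,y)=\max_{i,k}\left\{\frac{\|(y_i-x_i)-(y_k-x_k)\|}{\eta\|x_i-x_k\|},\ \frac{\|y_i-x_i-\tau\ell e\|}{\eta'\|e\|}\right\},
\]
omitting the first term when $i=k$. It suffices to find $y\in Z_1$ with $f(1,y)\in\cO$.

Let $C\in R_{>0}$ satisfy $1<v(C)<1/\delta'$. The set of $\tau$ for which some $y\in Z_\tau$ has $f(\tau,y)\le C\tau$ contains $0$. It is the projection of a closed bounded set definable in the o-minimal structure $R$, so it has a maximum $\tau$. Let $y$ be a witness, and suppose that $\tau<1$. The bound on $f$ gives $v(y_i-y_k)=v(x_i-x_k)$ and $v(y_i-x_*)\le\delta'r$. Apply Lemma~\ref{lem:ext} to $\{x_*,y_1,\dots,y_N\}$. As $\pi\Xi_{y_i}=\id$, the implicit function theorem gives, for small $s>0$, points $y_i(s)$ in the stratum of $y_i$ with
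\[
\pi y_i(s)=\pi y_i+se,\qquad y_i(s)=y_i+s\,\Xi_{y_i}e+o(s).
\]
We have $v((\Xi_{y_i}-\Xi_{y_k})e)\le\delta\,v(x_i-x_k)$ and $v((\Xi_{y_i}-\ell)e)\le\delta'v(e)$. Hence $f(\tau+s,y(s))\le f(\tau,y)+C's+o(s)$ for some $C'\in\cO$. Since $C'<C$, this contradicts the maximality of $\tau$.

So $f(1,\cdot)$ has a minimum on $Z_1$, and this minimum is at most $C$ for every $C$ as above. As the value group is dense, the minimum lies in $\cO$.
\end{proof}

\subsection{The o-minimal case}

\begin{thm}\label{thm:real}
In \textup{(OMIN)}, a stratification is valuative Lipschitz if and only if it is a \lt-stratification. In that case its canonical translaters satisfy \eqref{E1} and \eqref{E2}.
\end{thm}

\begin{proof}
One direction is Fact~\ref{fact:known}(1). Let $\cS$ be valuative Lipschitz. Proposition~\ref{prop:move} and Theorem~\ref{thm:alpha} give \eqref{E1}, so by Proposition~\ref{prop:t2} it remains to prove \eqref{E2}.

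The quotient $(\alpha_{\lambda e}x-x)/\lambda$ has valuation $v(e)$. By Fact~\ref{fact:omin}(1), it has a limit $D_xe$ as $\lambda\to0^+$. The map $D_x$ is positively homogeneous. It is additive by \eqref{E1} and $\alpha_{e+e'}=\alpha_e\alpha_{e'}$, so it is linear. Moreover, \eqref{E1} gives $v(D_xe-D_{x'}e)\le v(e)v(x-x')/r$.

Put $\gamma=v(e)^2/r$ and $g(\lambda)=\alpha_{\lambda e}x-x-\lambda D_xe$ for $\lambda\in[0,1]$. This map is continuous, and its right derivative $D_{\alpha_{\lambda e}x}e-D_xe$ has valuation at most $\gamma$. One of the convex sets given by Fact~\ref{fact:omin}(1) contains two rational numbers, and hence an interval $[p/q,(p+1)/q]$ with $p,q$ integers. By the o-minimal mean value theorem, the increment of $g$ over this interval has valuation at most $\gamma$. By \eqref{E1}, the increments over any two of the intervals $[k/q,(k+1)/q]$ differ by at most $\gamma$. Summing them, we get $v(g(1))\le\gamma$.
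\end{proof}

\section{The definable isotopy theorem}\label{sec:iso}

\subsection{Statement and reduction to valued fields}
The next definition applies to o-minimal fields and to $\C$.

\begin{defn}
Let $x\in S_d$ and $\rho>0$. An \emph{$\varepsilon$-trivialization at $(x,\rho)$} is a map $h$ from the Euclidean ball of radius $\rho$ around $x$ to the ambient space such that $h(x)=x$, the map $h-\id$ is $\varepsilon$-Lipschitz, and $h(y)$ and $h(y')$ lie in the same $S_j$ whenever $y-y'\in T_x$. It is \emph{normalized} if $P_x\circ h=P_x$ and $h$ is the identity on $x+T_x^\perp$.
\end{defn}

For $\varepsilon<1$, a definable normalized $h$ is a bi-Lipschitz homeomorphism onto a neighbourhood of $x$. It identifies $\cS$ there with the product of $T_x$ and the normal slice.

\begin{thm}\label{thm:isotopy}
Let $R$ be a power-bounded o-minimal field and let $\cS$ be a definable Lipschitz stratification of $R^n$. There is $C\in R$ such that for all $d$, all $x\in S_d$ and all $0<\rho\le\dist(x,X_{d-1})/C$, there is a definable normalized $\varepsilon$-trivialization at $(x,\rho)$ with
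\[
\varepsilon=C\rho/\dist(x,X_{d-1}).
\]
These maps can be chosen to form a definable family.
\end{thm}

In particular, a semialgebraic Lipschitz stratification is semialgebraically bi-Lipschitz trivial along its strata, and likewise for globally subanalytic ones. The valuative form of the theorem is the following.

\begin{prop}\label{prop:iso}
Assume \textup{(OMIN)} and let $\cS$ be valuative Lipschitz. Suppose that $0\in S_d$, that $T_0=K^d\times\{0\}$, and that $r=v(0-X_{d-1})$ is finite. Let $\pi$ be the projection to the first $d$ coordinates, and let $\rho>0$ with $\delta=v(\rho)/r<1$. Then there is an $\Lo(K)$-definable $\delta$-risometry $G\colon K^n\to K^n$ with $\pi G=\pi$, which is the identity on $\ker\pi$, and such that $G(e+y)$ and $y$ lie in the same $S_j$ whenever $e\in T_0$, $y\in\ker\pi$ and $\|e\|,\|y\|\le\rho$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:isotopy} using Proposition~\ref{prop:iso}]
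Add constants for $R$ to the language. By Fact~\ref{fact:known}(2), $\cS$ is valuative Lipschitz in every elementary extension $K$ in which the convex hull $\cO$ of $R$ is a proper subring. If $X_{d-1}=\emptyset$, then $h=\id$ works by Proposition~\ref{prop:t2}.

Suppose that the theorem fails for some other $d$. By definable choice and compactness, there are such a $K$, a point $x\in S_d$ and $\rho>0$ with $\rho/\dist(x,X_{d-1})\in\cM$, such that for no $C\in R$ there is an $\Lo(K)$-definable trivialization as required. After a translation and an orthogonal change of coordinates, Proposition~\ref{prop:iso} applies. By Fact~\ref{fact:sup}, the Lipschitz constant of $G-\id$ has valuation at most $\delta$. So it is at most $C\rho/\dist(x,X_{d-1})$ for some $C\in R$, a contradiction.
\end{proof}

\subsection{Removing the valuation}
The canonical translater already trivializes $\cS$, but its definition uses the valuation. We will deform it, one stratum at a time, by sliding points along sheets.

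\begin{lem}\label{lem:slide}
Assume \textup{(OMIN)} and let $\cS$ be valuative Lipschitz. Let $B$ be an open ball of finite radius $r$ and $0<\delta<1$. Let $q,b\in B$ with $v(q-b)\le\delta r$, and let $P$ be the orthogonal projection onto a subspace $W$ with $\res(W)=\bar V_B$. Then there is a unique point $z=\alpha_w(q)$ in $b+W^\perp$, and $v(w)\le\delta r$. If $z'$ is obtained in the same way from $q',b',P'$, then
\[
v\big((z-b)-(z'-b')\big)\le\max\big\{v\big((q-b)-(q'-b')\big),\ \delta\,v(q-q'),\ \delta r\,v(P-P')\big\}.
\]
\end{lem}

\begin{proof}
The matrix $P$ has entries in $\cO$, and $\rv(Pu)=\rv(u)$ if $\dir(u)\subseteq\bar V_B$. Hence $w\mapsto\pi_BP(\alpha_wq-q)$ is a definable risometry fixing $0$. By Fact~\ref{fact:omin}(2), it takes the value $\pi_BP(b-q)$ exactly once, at some $w$ with $v(w)\le\delta r$. This is the first claim.

Let $\gamma$ be the maximum in the statement, and write
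\[
(z-b)-(z'-b')=\big[(q-b)-(q'-b')\big]+\big[(\alpha_wq-q)-(\alpha_wq'-q')\big]+\big[\alpha_wq'-\alpha_{w'}q'\big].
\]
The first two brackets have valuation at most $\gamma$, the second one by \eqref{E1}. The image of the left hand side under $P$ is $(P'-P)(z'-b')$, which also has valuation at most $\gamma$. Since $P$ preserves the valuation of the third bracket, that bracket has valuation at most $\gamma$ too.
\end{proof}

We say that $z$ is obtained by \emph{sliding $q$ into $b+W^\perp$}.

\begin{proof}[Proof of Proposition~\ref{prop:iso}]
Write points as $p=e+y$ with $e\in T_0$ and $y\in\ker\pi$. Put $\Omega=\{p:v(p)\le v(\rho)\}$ and
\[
X_j^\circ=\{e+y\in\Omega:y\in X_j\},\qquad Q_j=\{e+y\in X_j^\circ:\|e\|\le\rho,\ \|y\|\le2^{n-j}\rho\}.
\]
For $j=d-1,\dots,n$, we construct $\delta$-risometries $\varphi_j\colon\Omega\to\Omega$ and $G_j\colon K^n\to K^n$ such that:
\begin{enumerate}
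\item[(a)] both maps respect $\pi$ and are the identity on $\ker\pi$;
\item[(b)] $\varphi_j$ is definable, hence bijective, and $\varphi_j^{-1}(X_i)=X_i^\circ$ for all $i$;
\item[(c)] $G_j$ is $\Lo(K)$-definable and agrees with $\varphi_j$ on $Q_j$.
\end{enumerate}
Then $G=G_n$ is as required.

To start, take $G_{d-1}=\id$ and $\varphi_{d-1}(e+y)=\alpha_{\pi e}(y)$, using the canonical translater of $B(0,{<}r)$. This is a $\delta$-risometry by \eqref{E1} and \eqref{E2}, because $D_0$ is the inclusion of $T_0$ and $v(D_x-D_0)\le\delta$ on $\Omega$. Note that $Q_{d-1}=\emptyset$. Now let $j\ge d$, and write $\varphi=\varphi_{j-1}$, $G=G_{j-1}$ and $Q=Q_j\setminus X_{j-1}^\circ$.

\emph{Step 1: Preparations.} For $p=e+y\in\Omega\setminus X^\circ_{j-1}$, put
\[
\sigma(p)=\min\{\rho,\dist(y,X_{j-1}\cap\ker\pi)\},\qquad r_p=v(\sigma(p)),\qquad B_p=B(p,{<}r_p),\qquad B'_p=\varphi(B_p).
\]
The balls $B_p$ partition $\Omega\setminus X_{j-1}^\circ$, and $r_{p'}\le\max\{r_p,v(p-p')\}$. The ball $B'_p$ has radius $r_p$ and is disjoint from $X_{j-1}$. Also $B'_y=B_y$, since $\varphi(y)=y$.

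Let $p\in Q$. The maps $\varphi$ and $G$ agree at some point at distance at most $r_p$ from $p$. For $j=d$, take $y$. For $j>d$, take $e+y'$, where $y'$ is a point of $X_{j-1}\cap\ker\pi$ nearest to $y$. As $0\in X_{j-1}$, we have $\|y'\|\le2\|y\|$, so $e+y'\in Q_{j-1}$. Therefore
\begin{equation}\label{eq:close}
v(\varphi(p)-G(p))\le\delta r_p.
\end{equation}

Put $W_y=T_0\oplus(T_y\cap\ker\pi)$. Its orthogonal complement $N_y$ lies in $\ker\pi$. By Lemma~\ref{lem:sheets}(3), $\bar V_{B_y}$ and $\bar V_{B'_p}$ contain $\res(T_0)$, so $1,\dots,d$ are pivots of both. The space $W_y$ is spanned by $T_0$ and the last $j-d$ columns of $D_y^{B_y}$. Hence $\res(W_y)=\bar V_{B_y}$. By Proposition~\ref{prop:t2}, the orthogonal projections onto $W_y$ and $W_{y'}$ differ by at most $v(y-y')/r_p$, for $y'\in B_y\cap S_j\cap\ker\pi$. Finally, $y'\mapsto\varphi(e+y')$ maps short secants of $S_j\cap\ker\pi$ at $y$ to short secants of $S_j\cap B'_p$ with the same direction. So $\bar V_{B'_p}=\bar V_{B_y}$.

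\emph{Step 2: The map $g$.} For $p\in Q$, let $g(p)\in S_j$ be obtained by sliding $\varphi(p)$ into $G(p)+N_y$ within $B'_p$. This is possible by \eqref{eq:close}. On $Q_j\setminus Q$ and on $\ker\pi$, put $g=G$. The two definitions agree on $Q\cap\ker\pi$, and $g$ respects $\pi$.

We claim that $g$ is a $\delta$-risometry on $Q_j\cup\ker\pi$. Let $p\in Q$ and $p'\in Q_j$. If $v(p-p')\ge r_p$, we use that $g$ differs from $G$ by at most $\delta r_p$ at $p$, and by at most $\delta r_{p'}$ at $p'$ if $p'\in Q$. If $v(p-p')<r_p$, then $p'\in Q$, and Lemma~\ref{lem:slide} gives
\[
v\big((g(p)-G(p))-(g(p')-G(p'))\big)\le\delta\,v(p-p').
\]
The case $p'\in\ker\pi$ reduces to $p'=y$, since $g$ is the identity on $\ker\pi$ and $v(p-y)\le v(p-p')$.

\emph{Step 3: $g$ is $\Lo(K)$-definable.} For $p\in Q$, consider the sets
\[
Z=\{\nu\in N_y:v(\nu)<r_p,\ y+\nu\in S_j\},\qquad Z'=\{\nu\in N_y:v(\nu)<r_p,\ G(p)+\nu\in S_j\}.
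\]
They are finite, since a sheet meets a translate of $N_y$ at most once. For $\nu\in Z$, slide $\varphi(p+\nu)$ into $(G(p)+\nu)+N_y$ and call the result $G(p)+\psi(\nu)$. By Lemma~\ref{lem:slide}, $\psi\colon Z\to Z'$ is a $\delta$-risometry with $v(\psi(\nu)-\nu)\le\delta r_p$. Moreover $g(p)=G(p)+\psi(0)$. In the same way, for $\nu\in Z'$ we can slide $\varphi^{-1}(G(p)+\nu)-e$ into $(y+\nu)+N_y$ within $B_y$. This gives an injection $Z'\to Z$, so $\psi$ is bijective.

Fix $\kappa>0$ with $\delta<v(\kappa)^2<1$, independently of $p$. Consider the maps
\[
\chi\colon\{\nu\in N_y:\|\nu\|\le\kappa\sigma(p),\ y+\nu\in S_j\}\longrightarrow\{\nu\in N_y:G(p)+\nu\in S_j\}
\]
such that $\chi-\id$ is $\kappa$-Lipschitz and bounded in norm by $\kappa^2\sigma(p)$. The restriction of $\psi$ is such a map. Conversely, let $Z_0$ and $Z_0'$ consist of the elements of $Z$ and $Z'$ of valuation less than $v(\kappa)r_p$. Every such $\chi$ restricts to a risometry $Z_0\to Z'_0=\psi(Z_0)$, so $\chi(0)=\psi(0)$ by Fact~\ref{fact:unique}. The domain of $\chi$ is finite, and its cardinality is bounded independently of $p$ by o-minimality. Thus ``$g(p)=G(p)+\chi(0)$ for some such $\chi$'' is a definition of $g$ on $Q$ which does not use the valuation.

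\emph{Step 4: The maps $G_j$ and $\varphi_j$.} By Steps 2 and 3 and Fact~\ref{fact:sup}, $g-\id$ is $\Lambda$-Lipschitz for some $\Lambda\in K$ with $v(\Lambda)\le\delta$. Extend each of its last $n-d$ coordinates $f$ to $K^n$ by McShane's formula $q\mapsto\inf_p(f(p)+\Lambda\|q-p\|)$. This gives an $\Lo(K)$-definable $\delta$-risometry $G_j$ which extends $g$ and respects $\pi$.

For $q$ in a ball $B_p$ with $p\in Q$, put
\[
\varphi_j(q)=\alpha^{B'_p}_{w(q)}(\varphi(q)),\qquad w(q)=\pi_{B'_p}\big(G_j(q)-\varphi(q)\big),
\]
and put $\varphi_j=\varphi$ elsewhere. On $B_p$ we have $v(w(q))\le\delta r_p$ and $v(w(q)-w(q'))\le\delta\,v(q-q')$. By \eqref{E1}, $\varphi_j$ is a $\delta$-risometry on $B_p$. It differs from $\varphi$ by at most $\delta r_p$ there, so it is a $\delta$-risometry on all of $\Omega$.

The first $d$ coordinates of $w$ vanish, and $w=0$ on $\ker\pi$. This gives (a). Property (b) holds because canonical translaters are uniformly definable and preserve the strata. For $p\in Q$, the point $g(p)$ was obtained by sliding $\varphi(p)$, so $\varphi_j(p)=g(p)$. On $Q_j\setminus Q\subseteq Q_{j-1}$ we have $\varphi_j=\varphi=G=g$. This gives (c).
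\end{proof}

\section{Rigidity in the complex case}\label{sec:complex}

We now show that in (ACF) and (AN), the canonical translater of a finitely trivial stratification is analytic along its arcs. The estimate \eqref{E1} then becomes an instance of the Schwarz lemma.

\subsection{Henselian functions}
Assume (ACF). Let $H$ be the henselization of $\cO[s_1,\dots,s_m]$ at the maximal ideal $(\cM,s)$. It is a normal local domain with residue field $\bar K$ \cite[Tag~06DI]{St}. By the local structure of \'etale algebras \cite[Tag~00UE]{St}, each of its elements has the form $g_1(s,\zeta)/g_2(s,\zeta)$. Here $g_1,g_2$ are polynomials over $\cO$ with $g_2(0,0)\notin\cM$, and $\zeta$ is the root in the maximal ideal of some $f\in\cO[s,Z]$ with $f(0,0)\in\cM$ and $\partial_Zf(0,0)\notin\cM$.

By Hensel's lemma, the elements of $K\otimes_\cO H$ therefore define functions on $\cM^m$, given by the same formula in all algebraically closed valued extensions of $K$. We call them \emph{regular}. Since $f$ is regular of degree one in $Z$ in the sense of \cite[Definition~4.1.1]{CL}, Weierstrass preparation shows that regular functions are analytic for every analytic structure on $K$. So are their restrictions to open or closed balls in coordinate subspaces.

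Let $L$ be the fraction field of $H$ and let $H^+$ be the integral closure of $H$ in an algebraic closure $\bar L$. As $H$ is henselian, $H^+$ is local. Its maximal ideal $\fm^+$ has residue field $\bar K$. Let $\mathcal V$ be the set of valuations of $\bar L$ whose rings dominate $H^+$. The intersection of these rings is $H^+$ \cite[Tag~090P]{St}. For $\nu\in\mathcal V$, the valued field $(\bar L,\nu)$ is an elementary extension of the pure valued field $K$. It contains the point $s=(s_1,\dots,s_m)$, at which each regular function takes itself as value. We obtain a maximum principle:
\begin{equation}\label{eq:max}
\text{a regular function with values in $\cO$ lies in $H^+\cap L=H$.}
\end{equation}
Moreover $H/(s)^k=\cO[s]/(s)^k$ for all $k$, as the latter ring is henselian.

\begin{lem}\label{lem:hensel}
Consider finitely many polynomials in $y=(y_1,\dots,y_n)$ with regular coefficients. For $u\in\cM^m$, let $Y(u)$ be their common zero set in $\cM^n$ at $s=u$. Suppose that all $Y(u)$ have the same finite cardinality $N$, and that the distances between distinct points of $Y(u)$ lie in a fixed finite set. Then there are $z_1,\dots,z_N\in H^n$ such that $Y(u)=\{z_1(u),\dots,z_N(u)\}$ and $\rv(z_i(u)-z_k(u))$ does not depend on $u$.
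\end{lem}

\begin{proof}
Let $Y\subseteq\bar L^n$ be the zero set of the polynomials. For $\nu\in\mathcal V$, put $Y_\nu=Y\cap\cM_\nu^n$. The hypothesis is first order, so $Y_\nu$ has $N$ elements, and their distances lie in the given finite set.

Let $z\in Y_{\nu_0}$. We claim that $z\in(\fm^+)^n$. The centre of $\nu_0$ on the ring $F=H^+[z]$ is the maximal ideal $\mathfrak n=(\fm^+,z)$. Suppose that there is a prime $\mathfrak p$ with $\fm^+F\subseteq\mathfrak p\subsetneq\mathfrak n$. Choose valuation rings $\cO_{\nu'}\subseteq\cO_\nu$ of $\bar L$ containing $F$, with centres $\mathfrak n$ and $\mathfrak p$. Both dominate $H^+$, and $\cM_\nu\subseteq\cM_{\nu'}$. Thus $Y_\nu\subseteq Y_{\nu'}$. But $z\in Y_{\nu'}\setminus Y_\nu$, which is impossible as both sets have $N$ elements. So $F$ is quasi-finite over $H^+$ at $\mathfrak n$. Since $H^+$ is local and integrally closed, Zariski's main theorem \cite[Tag~00Q9]{St} gives $F=H^+$, proving the claim. Consequently $Y_\nu=Y^+:=Y\cap(\fm^+)^n$ for every $\nu$.

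Choose $c_1,c_2,\dots\in K$ whose valuations are the possible distances, in decreasing order. Let $z\ne z'$ be in $Y^+$. The vector $(z-z')/c_1$ is integral for all $\nu$, so its entries lie in $H^+$. If they all lie in $\fm^+$, then $(z-z')/c_2$ is integral for all $\nu$, and so on. Hence $z-z'=c_kw$ for some $k$ and some $w\in(H^+)^n$ with non-zero residue.

An automorphism of $\bar L$ over $L$ preserves $Y^+$ and $H^+$, and it acts trivially on $H^+/\fm^+=\bar K$. It therefore induces a risometry of $Y^+$ for $\nu_0$, which is the identity by Fact~\ref{fact:unique}. So the points of $Y^+$ and the vectors $w$ have entries in $H^+\cap L=H$. Evaluating at $u$ gives $N$ points of $Y(u)$ whose differences have constant non-zero $\rv$, and these exhaust $Y(u)$.
\end{proof}

\subsection{The arcs are analytic}
In (AN), we call a map \emph{subanalytic} if it is definable with parameters in the ultrapower of $\R_{\mathrm{an}}$. We take $m=1$ and call a function on $\cM$ \emph{regular} if it is subanalytic and holomorphic on each disc of infinitesimal radius around $0$. The classical theorems on holomorphic functions apply to these by transfer.

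\begin{prop}\label{prop:regular}
Assume \textup{(ACF)} or \textup{(AN)}, and let $\cS$ be finitely trivial. Let $t\colon\cM^m\to K^n$ be regular and such that $(B,t(s))$ is admissible for all $s$. Then $s\mapsto\Phi^B_{t(s)}(x)$ is regular for every $x\in B$.
\end{prop}

\begin{proof}
It suffices to treat $x\in X_d$. Indeed, for any other $x$, the map $s\mapsto t(s)_x$ is then an average of regular maps, and descending induction on $d$ applies to $(B_x,t(s)_x)$.

Let $\Sigma_B(\pi x)=\{a_1,\dots,a_N\}$, and choose $c$ with $v(c)=r$. Put $b_i(s)=\Phi^B_{t(s)}(a_i)$ and
\[
Y=\{(s,y):\pi y=0,\ x+t(s)+cy\in X_d\}.
\]
The points $y\in\cM^n$ in the fiber of $Y$ over $s$ correspond exactly to $b_1(s),\dots,b_N(s)$. By Fact~\ref{fact:unique}, this is the only enumeration with $\rv(b_i(s)-b_k(s))=\rv(a_i-a_k)$. In (ACF), the claim now follows from Lemma~\ref{lem:hensel}.

In (AN), restrict $s$ to a closed disc of infinitesimal radius. The least $\tau$ such that the fiber of $Y$ over $s$ has $N$ points with $\|y\|\le\tau$ is a subanalytic function of $s$ with infinitesimal values. By Fact~\ref{fact:sup}, it is bounded by an infinitesimal $\varepsilon$. Thus $Y_\varepsilon=Y\cap\{\|y\|\le\varepsilon\}$ is subanalytic, closed and bounded, and its fibers consist of exactly our $N$ points.

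Define the distortion of an enumeration $(b'_i)_i$ of these points as
\[
\max_{i\ne k}\|(b'_i-b'_k)-(a_i-a_k)\|/\|a_i-a_k\|.
\]
Only the enumeration $(b_i(s))_i$ has infinitesimal distortion. So the minimal distortion is again bounded by an infinitesimal $\varepsilon'$, and $(b_i(s))_i$ is the unique enumeration of distortion at most $\varepsilon'$. The graph of $(b_i)_i$ is therefore subanalytic, closed and bounded, so each $b_i$ is continuous. Over the open disc, the graph of $(b_i-x-t)/c$ is open and closed in the analytic set $Y$. A continuous map on a disc with analytic graph is holomorphic.
\end{proof}

\begin{thm}\label{thm:acf}
In \textup{(ACF)}, the following conditions on $\cS$ are equivalent:
\begin{enumerate}
\item it is finitely trivial;
\item it is a t-stratification;
\item it is a \lt-stratification;
\item it is an arc-wise analytic t-stratification;
\item it is a valuative Lipschitz stratification.
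\end{enumerate}
\end{thm}

\begin{proof}
Conditions (3) and (4) imply (2), which implies (1). Condition (3) implies (5) by Fact~\ref{fact:known}(1), and (5) implies (1) by Proposition~\ref{prop:move}. It remains to deduce (3) and (4) from (1).

Let $v(c)=r$. By Proposition~\ref{prop:regular}, $s\mapsto\alpha_{cs}x$ is regular on $\cM^d$. By \eqref{eq:max}, the entries of $(\alpha_{cs}x-x)/c$ lie in $H$. They vanish at $0$, so they are linear modulo $(s)^2H$. This is \eqref{E2}.

If $v(c')=v(x-x')$, then the entries of $((\alpha_{cs}x-x)-(\alpha_{cs}x'-x'))/c'$ also lie in $H$, because $\alpha_{cs}$ is a risometry. They vanish at $0$, so they lie in $(s)H$. This is \eqref{E1}.

Now Proposition~\ref{prop:t2} gives (3). The arcs \eqref{eq:arcs} are graphs of restrictions of regular maps, and they are affine subspaces if $B'=K^n$. This gives (4).
\end{proof}

\subsection{A converse to Mostowski's isotopy theorem}

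\begin{thm}\label{thm:converse}
Let $X_0\subseteq\dots\subseteq X_n=(\C^n,0)$ be germs of complex analytic sets such that each $S_j$ is empty or a manifold of dimension $j$. For $x\in S_d$, write $R(x)=\dist(x,X_{d-1})$. The following are equivalent:
\begin{enumerate}
\item $\cS$ is a Lipschitz stratification.
\item There is $C>0$ such that a $(C\rho/R(x))$-trivialization at $(x,\rho)$ exists whenever $\|x\|\le1/C$ and $\rho\le R(x)/C$.
\item For every $\varepsilon>0$ there is $c>0$ such that an $\varepsilon$-trivialization at $(x,\rho)$ exists whenever $\|x\|\le c$ and $\rho\le cR(x)$.
\end{enumerate}
\end{thm}

No tameness or holomorphy is assumed of the trivializations in (3).

\begin{proof}
The implication (1)$\Rightarrow$(2) is Mostowski's isotopy theorem. By \cite{Mos} and \cite[Proposition~1.5]{Par88}, a unit vector $w\in T_x$, together with the zero field on $X_{d-1}$, extends to a vector field tangent to the strata with Lipschitz constant $O(1/R(x))$. Do this for an orthonormal real basis $w_1,\dots,w_{2d}$ of $T_x$. The flows $\Psi_k^\tau$ of these fields preserve the strata, and
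\[
h\Big(y+\sum_k\tau_kw_k\Big)=\Psi_1^{\tau_1}\circ\dots\circ\Psi_{2d}^{\tau_{2d}}(y)\qquad(y\in x+T_x^\perp)
\]
is as required. The implication (2)$\Rightarrow$(3) is clear. Assume (3) and pass to the setting (AN).

\emph{Step 1: $\cS$ is finitely trivial.} Given $B$, fix $x\in S_d\cap B$ and let $\pi$ be the pivot projection of $\bar V_B=\res(T_x)$. Given $A$ and $e$, choose $\rho$ with $v(\rho)<r$, and with $v(\rho)$ larger than $v(e)$ and all $v(a-x)$, $a\in A$. Then $\rho/R(x)$ is infinitesimal. By (3) and overspill, there is an internal $\varepsilon$-trivialization $h$ at $(x,\rho)$ with $\varepsilon$ infinitesimal.

By the contraction principle, each $a\in A$ equals $h(y_a)$ for some $y_a$, and there is $w_a\in T_x$ with $\pi(h(y_a+w_a)-a)=e$. Subtracting two of these equations gives $v(w_a-w_{a'})\le v(\varepsilon)v(a-a')$. So $a\mapsto h(y_a+w_a)$ is a move by $e$.

\emph{Step 2: \eqref{E1} holds.} Let $e_0\in K^d$ with $v(e_0)=r$. By Proposition~\ref{prop:regular}, the map
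\[
g(s)=(\alpha_{se_0}y-y)-(\alpha_{se_0}y'-y')
\]
is regular, for $y,y'\in B$. It vanishes at $0$ and satisfies $\|g(s)\|\le\|y-y'\|$. By the Schwarz lemma, $\|g(s)\|\le\|y-y'\|\,|s|/\tau$ for every infinitesimal $\tau>|s|$. Letting $v(\tau)$ tend to $1$, we get $v(g(s))\le v(s)v(y-y')$.

\emph{Step 3: Lipschitz vector fields.} Let $x\in S_d\cap\bB$ and $w\in T_x$, and let $B=B(x,{<}v(R(x)))$. For $y\in B$, let $\xi(y)$ be the derivative of $s\mapsto\alpha_{s\pi w}(y)$ at $0$. Then $\xi(y)\in T_y$ and $\xi(x)=w$, and Step 2 gives $v(\xi(y)-\xi(y'))\le v(w)v(y-y')/v(R(x))$. For infinite $C$, multiply $\xi$ by $\max\{0,1-C\|y-x\|/R(x)\}$ and extend it by zero. This shows that the following statement holds for every infinite $C$, and hence also in $\C^n$ for some real $C$:
\begin{itemize}
\item[$(*)$] If $\|x\|\le1/C$, $w\in T_x$, and $A\ni x$ has at most $n+2$ points, then there are vectors $\xi(y)\in T_y$, $y\in A$, such that $\xi(x)=w$ and $\xi$ is $(C^2\|w\|/R(x))$-Lipschitz.
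\end{itemize}

\emph{Step 4: Mostowski's inequalities.} Let $A=\{a_0,\dots,a_m\}$ be a plain or augmented chain near $0$, and put $R_i=\dist(a_0,X_{d_i-1})$. We write $\lesssim$ for inequalities up to a factor independent of the chain. The definition of chains gives $R(a_i)\ge R_i/2$ and $\|a_i-a_{i+1}\|\lesssim R_i$.

Let $w$ be a unit vector and put $w_i=P_{a_i}\cdots P_{a_m}w$ and $w_{m+1}=w$. For $i=m,\dots,1$, we find a tangent field $\xi_i$ on $A$ with $\xi_i(a_i)=w_i$ and Lipschitz constant $\lesssim1/R_m$. For $i=m$ this is $(*)$. Given $\xi_{i+1}$, the vector
\[
w_i-\xi_{i+1}(a_i)=P_{a_i}\big(\xi_{i+1}(a_{i+1})-\xi_{i+1}(a_i)\big)
\]
has norm $\lesssim R_i/R_m$. We extend it by $(*)$ and add the result to $\xi_{i+1}$.

Comparing $\xi_1(a_1)$ with $\xi_1(a_0)$, we get $\|(1-P_{a_0})w_1\|\lesssim\|a_0-a_1\|/R_m$. This is the inequality for plain chains. For augmented chains, write
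\[
(P_{a_0}-P_{a_1})w_2=-(1-P_{a_0})w_1+P_{a_0}(1-P_{a_1})\cdot(1-P_{a_1})w_2.
\]
The first term has just been estimated. By $(*)$ at $a_0$,
\[
\|P_{a_0}(1-P_{a_1})\|=\|(1-P_{a_1})P_{a_0}\|\lesssim\|a_0-a_1\|/R_1.
\]
Finally $\|(1-P_{a_1})w_2\|\lesssim R_1/R_m$, trivially if $m=1$ and by means of $\xi_2$ otherwise.
\end{proof}

\begin{cor}\label{cor:C1}
Let $\cS$ and $\cS'$ be complex analytic stratifications of $(\C^n,0)$, and let $f$ be a germ of a real $C^1$-diffeomorphism with $f(S_j)=S'_j$ for all $j$. If $\cS$ is Lipschitz, then so is $\cS'$.
\end{cor}

\begin{proof}
Let $f_x$ be the affine approximation of $f$ at $x$. Its linear part maps $T_x$ onto the tangent space of $\cS'$ at $f(x)$. On small balls around $f(x)$, the map $f\circ f_x^{-1}-\id$ has a small Lipschitz constant, uniformly in $x$. So $h\mapsto f\circ h\circ f_x^{-1}$ transports condition (3) of Theorem~\ref{thm:converse} from $\cS$ to $\cS'$.
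\end{proof}

Over $\R$, both the corollary and the implication (3)$\Rightarrow$(1) fail. Stratify $(\R^2,0)$ by the curve $y^3=x^4$ and its complement. This is the image of a linear stratification under a $C^1$-diffeomorphism, but the tangent line of the curve is not a Lipschitz function of the point.

\section{Future directions}\label{sec:future}

\subsection{Open questions}
Our proof of Theorem~\ref{thm:converse} uses closeness to the identity in order to match the balls $B_x$ in different fibers.

\begin{ques}
Does Theorem~\ref{thm:converse} remain true if, in (3), the trivializations are only required to be bi-Lipschitz with a uniform constant? This would make Mostowski's condition an ambient bi-Lipschitz invariant of complex stratifications.
\end{ques}

Theorem~\ref{thm:isotopy} bounds the distortion by the radius of the ball, whereas \eqref{E1} bounds it by the length of the displacement along the stratum.

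\begin{ques}
Can the definable trivializations of Theorem~\ref{thm:isotopy} be chosen such that, for $e\in T_x$, the restriction of $h-\id$ to the slice $x+e+T_x^\perp$ has Lipschitz constant at most $C\|e\|/\dist(x,X_{d-1})$?
\end{ques}

\begin{thebibliography}{99}

\bibitem{BH} D.~Bradley-Williams and I.~Halupczok, \emph{Riso-stratifications and a tree invariant}, arXiv:2206.03438.

\bibitem{CHR} R.~Cluckers, I.~Halupczok and S.~Rideau-Kikuchi, \emph{Hensel minimality I}, Forum Math. Pi 10 (2022), e11.

\bibitem{CL} R.~Cluckers and L.~Lipshitz, \emph{Fields with analytic structure}, J. Eur. Math. Soc. 13 (2011), 1147--1223.

\bibitem{CS} M.~Coste and M.~Shiota, \emph{Thom's first isotopy lemma: a semialgebraic version, with uniform bound}, in Real analytic and algebraic geometry (Trento, 1992), de Gruyter, 1995, 83--101.

\bibitem{CH} P.~Cubides Kovacsics and I.~Halupczok, \emph{Arc-wise analytic t-stratifications}, arXiv:2106.11289.

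\bibitem{vdD} L.~van den Dries, \emph{$T$-convexity and tame extensions II}, J. Symbolic Logic 62 (1997), 14--34.

\bibitem{DL} L.~van den Dries and A.~H. Lewenberg, \emph{$T$-convexity and tame extensions}, J. Symbolic Logic 60 (1995), 74--102.

\bibitem{Hal} I.~Halupczok, \emph{Non-Archimedean Whitney stratifications}, Proc. Lond. Math. Soc. 109 (2014), 1304--1362.

\bibitem{HY} I.~Halupczok and Y.~Yin, \emph{Lipschitz stratifications in power-bounded o-minimal fields}, J. Eur. Math. Soc. 20 (2018), 2717--2767.

\bibitem{Mos} T.~Mostowski, \emph{Lipschitz equisingularity}, Dissertationes Math. 243 (1985).

\bibitem{NV} N.~Nguyen and G.~Valette, \emph{Lipschitz stratifications in o-minimal structures}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016), 399--421.

\bibitem{Par88} A.~Parusi\'nski, \emph{Lipschitz properties of semi-analytic sets}, Ann. Inst. Fourier 38 (1988), 189--213.

\bibitem{Par94} A.~Parusi\'nski, \emph{Lipschitz stratification of subanalytic sets}, Ann. Sci. \'Ec. Norm. Sup\'er. 27 (1994), 661--696.

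\bibitem{St} The Stacks Project, \url{https://stacks.math.columbia.edu}.

\bibitem{Tei} B.~Teissier, \emph{Vari\'et\'es polaires II}, in Algebraic geometry (La R\'abida, 1981), Lecture Notes in Math. 961, Springer, 1982, 314--491.

\bibitem{Val05} G.~Valette, \emph{Lipschitz triangulations}, Illinois J. Math. 49 (2005), 953--979.

\bibitem{Val21} G.~Valette, \emph{Regular vectors and bi-Lipschitz trivial stratifications in o-minimal structures}, arXiv:2110.05759.

\end{thebibliography}

\end{document}
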